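# Event horizon jumping in vacuum gravitational collapse: crossing extremal Kerr

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth one-parameter family of smooth, asymptotically flat vacuum Cauchy data on $\mathbb R^3$ which crosses extremality. For $a\le M$, the data collapse to an exact Kerr black hole in finite advanced time, and no energy reaches null infinity. At $a=M$, the event horizon and the final Bondi mass both jump. For $a>M$, a neighborhood of the extremal horizon becomes visible, and an amount of energy bounded below independently of $a$ arrives at null infinity after a delay $4\pi M^2(a^2-M^2)^{-1/2}+O(1)$. The proof rests on an event horizon gluing theorem which holds for all $|a|\le M$, gives $C^\infty$ solutions, and is stable under arbitrary small vacuum perturbations of the Kerr exterior.

## 1 Introduction

Characteristic gluing joins two solutions of the Einstein vacuum equations
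$$\mathrm{Ric}(g)=0\tag{1.1}$$
along a null hypersurface. Kehle and Unger [KU23] used it to form Kerr black holes with prescribed $M$ and $|a|\ll M$ in finite advanced time, from data of class $H^{7/2-}_{\rm loc}\times H^{5/2-}_{\rm loc}$ lying outside the black hole. Czimek [Cz26] recently reached $|a|=M$ in the same class. The Kerr family itself continues smoothly beyond $|a|=M$, which suggests the following problem.

**Question.** Can a family of vacuum collapse solutions be continued through extremality? If so, what happens to the event horizon, and what is seen at infinity?

Our main result shows that such a continuation exists and undergoes a discontinuous transition. Throughout, compact subsets of nearby spacetimes are identified by Cauchy stability.

**Theorem 1.** *Let $M>0$. There are constants $\varepsilon,c,C>0$ and a smooth family $\{\Psi_a\}_{|a-M|<\varepsilon}$ of $C^\infty$ vacuum Cauchy data on $\Sigma\cong\mathbb R^3$, equal to Kerr data with parameters $(M,a)$ outside a fixed compact set, whose maximal future developments $\mathcal M_a$ have the following properties.*

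*(i) **Collapse.** For every $a$, $\Sigma\subset J^-(\mathcal I^+)$. For $a\le M$, null infinity is complete and a black hole forms. Outside a compact set, its domain of outer communication and event horizon are exactly those of Kerr. In particular, the Bondi mass equals $M$ at all times.*

*(ii) **The horizon jumps.** The closure of $J^-(\mathcal I^+)$ in $\mathcal M_M$, which includes the whole event horizon, has an open neighborhood $\mathcal U$ containing no trapped surface. Every compact subset of $\mathcal U$ lies in $J^-(\mathcal I^+)$ in $\mathcal M_a$ for all $a>M$ close enough to $M$.*

*(iii) **The final Bondi mass jumps.** For $a>M$, put*
$$u_a=\frac{4\pi M^2}{\sqrt{a^2-M^2}}.$$
*With retarded time $u$ normalized by (4.4), the Bondi mass equals $M$ for $u\le u_a-C$. It is at most $M-c$ on a cut of $\mathcal I^+$ on which $|u-u_a|\le C$.*

Part (ii) can be expressed without identifying spacetimes. Fix a vector $V$ tangent to $\Sigma$ with $|V|<1$. Let $\Gamma_a$ be the timelike geodesic of $\mathcal M_a$ with initial velocity $n+V$, where $n$ is the future unit normal, and let $T_a=\sup\{T:\Gamma_a(T)\in J^-(\mathcal I^+)\}$.

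**Corollary 1.** *If $\Gamma_M$ enters the black hole, then*
$$\lim_{a\uparrow M}T_a=T_M<\liminf_{a\downarrow M}T_a.$$

To prove Theorem 1 we must glue to superextremal and to radiating exteriors, smoothly in the parameters. The next result allows this. Its precise form is Theorem A in Section 3.4.

**Theorem 2.** *Let $|a|\le M$. Every smooth vacuum data set sufficiently close to a horizon-penetrating Kerr slice occurs, down to a radius $r_0<r_+$, in the development of smooth vacuum data on $\mathbb R^3$. The initial hypersurface lies in the past of the part $\{r>r_+\}$ of the slice, and the construction is smooth in parameters.*

**Corollary 2.** *Every Kerr black hole with $|a|\le M$ forms in finite advanced time from $C^\infty$ vacuum data on $\Sigma\cong\mathbb R^3$ with $\Sigma\subset J^-(\mathcal I^+)$.*

*Remark 1.1.* We do not show that $\mathcal M_a$ disperses for $a>M$. A black hole may still form to the future of the region we control. We also make no claim about the past of $\Sigma$ or about antitrapped surfaces. The constant $c$ is small and not explicit.

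### 1.1 Earlier work on characteristic gluing

The perturbative theory for (1.1) is due to Aretakis, Czimek and Rodnianski [ACR21]. Czimek and Rodnianski [CR22] overcame its linear obstructions with high-frequency data, and Chruściel, Cong and Gray [CCG24] treated any finite number of transverse derivatives. Nonperturbative gluing began in spherical symmetry [KU22] and was carried over to vacuum in [KU23]. Numerical gluing to extremal black holes in five dimensions appears in [CGRS26].

The closest result to ours is [Cz26]. It glues exterior Kerr spheres to an extremal Kerr horizon of large mass, to order $C^2$, and disproves the third law in vacuum. Its target is exactly extremal, and the matching uses the degeneracy of the horizon. Theorem 2 covers a full neighborhood of each Kerr exterior. Its proof does not use the gluing theorems of [KU23] or [Cz26].

### 1.2 Extremal black holes as critical solutions

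Kehle and Unger [KU24] showed that extremal Reissner–Nordström lies on the threshold between collapse and dispersion for the spherically symmetric Einstein–Maxwell–Vlasov system. The idea that the event horizon jumps at extremality is theirs, and they conjectured that extremal Kerr is critical in vacuum. The extremal threshold in spherical symmetry is analyzed further in [AKU26]. A time scale with exponent $-1/2$ was observed numerically for charged matter in [Ea25].

Theorem 1 establishes the horizon jump, the mass jump and this exponent for a family of vacuum solutions. We know of no earlier proof of these effects in vacuum collapse. The full conjecture also requires dispersion on the superextremal side, which we do not prove.

### 1.3 Outline of the proof

Call data on a null hypersurface a *strict subsolution* if the Ricci tensor, restricted to the hypersurface, is positive definite. The gluing has three steps.

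1. We write down a strict subsolution joining a Minkowski sphere to a Kerr horizon sphere.
2. We decompose its Ricci tensor into squares and absorb each square by a high-frequency wave. The Kerr end is unchanged, and the other end moves arbitrarily little to first order.
3. We fill in that end by a spacelike ball. First-order control gives smallness in $H^{9/4}$, which suffices to evolve backwards past the bottom of the event horizon.

Higher transverse derivatives never have to be matched along the null hypersurface, which is why the solutions can be smooth.

The second step combines Nash's decomposition [Na54] with the averaging of Isaacson and Choquet-Bruhat [Is68, CB69]. Related uses of oscillating null data appear in [LR20, CR22]. The slow deformations in the first step resemble the collars of [MS15] and the long neck of [Cz26]. The third step uses solution operators as in Mao–Oh–Tao [MOT23], and the absence of Killing fields as in [CD03, CS06].

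For Theorem 1 we place a small outgoing pulse just behind the extremal horizon. For $a\le M$ it is hidden. For $a>M$ it drifts slowly through $r=M$ and escapes. In *outgoing* Kerr coordinates this passage is regular uniformly as $a\downarrow M$, so the escaping energy does not tend to zero.

## 2 Characteristic data and the Kerr family

### 2.1 Null data

*Null data* on $C=[v_1,v_2]\times S^2$ are a smooth tuple $x=(\gamma,\kappa,\varpi,\underline\chi)$. On each sphere, these are a metric, a function, a one-form and a symmetric two-tensor. A prime denotes $\partial_v$. We put $\chi=\frac12\gamma'$ and $\theta=\operatorname{tr}\chi$.

A null hypersurface with generator $L=\partial_v$ carries such data. If $\underline L$ is the other null normal of the spheres, with $g(L,\underline L)=-2$, then
$$\nabla_LL=\kappa L,\qquad \varpi_A=-\tfrac12g(\nabla_AL,\underline L),\qquad \underline\chi_{AB}=g(\nabla_A\underline L,\partial_B).$$
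Conversely, any $x$ is induced on $\{y=0\}$ by the metric
$$g=2\,dv\,dy-2y\kappa\,dv^2-4y\,\varpi\,dv+\gamma-y\underline\chi.\tag{2.1}$$

The restriction $\mathcal R[x]$ of the Ricci tensor to $TC$ depends only on $x$. By the null structure equations (see [GJ06]),
$$\begin{aligned}
\mathcal R_{vv}&=-\theta'+\kappa\theta-|\chi|^2,\\
\mathcal R_{vA}&=(\varpi'+\theta\varpi-d\kappa+\operatorname{div}\chi-d\theta)_A,\\
\mathcal R_{AB}&=\big(\underline\chi'+(\kappa+\tfrac12\theta)\underline\chi+\tfrac12(\operatorname{tr}\underline\chi)\chi-E\big)_{AB}-\chi_A{}^C\underline\chi_{CB}-\chi_B{}^C\underline\chi_{CA}.
\end{aligned}\tag{2.2}$$
Here the operators act on the spheres, $K$ is the Gauss curvature, and
$$E_{AB}=\nabla_A\varpi_B+\nabla_B\varpi_A+2\varpi_A\varpi_B-K\gamma_{AB}.$$

We call $x$ *vacuum* if $\mathcal R[x]=0$, and a *strict subsolution* if $\mathcal R[x]>0$ on all of $C$. The *sphere data* at $v$ are $(\gamma,\chi,\varpi,\underline\chi)$. The *state* at $v$ is $(\gamma,\theta,\varpi,\underline\chi)$.

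Given $\mathcal R$, $\kappa$ and the conformal class of $\gamma$, (2.2) is a triangular system of ODEs for the state. Multiplying $\gamma$ by a constant leaves $\mathcal R$ unchanged. Rescaling $v$ gives the *boost* $(\chi,\kappa,\underline\chi)\mapsto(\chi/\lambda,\kappa/\lambda,\lambda\underline\chi)$.

### 2.2 Reference data for Kerr

Let $\rho^2=r^2+a^2\cos^2\vartheta$ and $\Delta=r^2-2Mr+a^2$. In ingoing coordinates the Kerr metric is given, for every $a$, by
$$\rho^2g^{-1}=a^2\sin^2\vartheta\,\partial_v^2+2(r^2+a^2)\partial_v\partial_r+\Delta\partial_r^2+2a(\partial_v+\partial_r)\partial_\varphi+\partial_\vartheta^2+\sin^{-2}\vartheta\,\partial_\varphi^2.\tag{2.3}$$
The function $t=v-r$ has timelike gradient. We write $N=\{t=0\}$ and $N_R=N\cap\{r>R\}$. After a reflection we may assume $a\ge0$.

For $0\le q\le1$ and $j\in\mathbb R$, with $z=\cos\vartheta$, set
$$Y=1+qz^2,\qquad Q=\frac{(1+q)(1-z^2)}{Y},\qquad Z=-\frac QY\,d\varphi,$$
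$$\gamma_q=\frac{dz^2}{Q}+Q\,d\varphi^2,\qquad \varpi_{q,j}=\tfrac12\,d\log Y+jZ.$$
These are smooth on $S^2$, and every $\gamma_q$ has the area form of the round metric $\gamma_0$.

**Lemma 2.1.** *For the pair $(\gamma_q,\varpi_{q,j})$,*
$$E=-(1-q^2)Y^{-2}\gamma_q-2(q-j^2)\,Z\otimes Z.\tag{2.4}$$
*For $a\le M$, the Kerr horizon with its Killing generator and its sections $\{v=\mathrm{const}\}$ carries $v$-independent data $(\gamma_K,\kappa_K,\varpi_K,\underline\chi_K)$. The metric $\gamma_K$ is a constant multiple of $\gamma_q$ with $q=a^2/r_+^2$, and $E=\kappa_K\underline\chi_K$. If $a<M$, then $\kappa_K>0$ and $\underline\chi_K<0$. If $a=M$, then $\kappa_K=0$ and $\varpi_K=\varpi_{1,1}$.*

The computation is in Appendix A.

### 2.3 The evolution results we use

We call a construction *stable* if it is continuous in $C^\infty_{\rm loc}$ and takes smooth finite-dimensional families to smooth families.

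**(E1)** Smooth vacuum Cauchy data have a maximal globally hyperbolic development, with the domain of dependence property. Compatible smooth vacuum data on two compact null hypersurfaces meeting in a sphere have a unique smooth development in a one-sided neighborhood of their union. On compact sets, both solutions are stable under perturbation of the data [Re90, Ri09, Lu12].

**(E2)** Let $s>2$. Smooth data on $\mathbb R^3$ for the reduced Einstein equations in wave coordinates, flat outside a compact set and sufficiently close to flat in $H^s\times H^{s-1}$, have a smooth solution on $[-3,3]\times\mathbb R^3$. It is uniformly close to the Minkowski metric [ST05].

**(E3)** Let $\mathcal S$ be a spacelike hypersurface reaching $\mathcal I^+$ in a vacuum spacetime with smooth conformal boundary. Let $\mathcal Q$ be a compact subset of its future domain of dependence in the conformal completion. A smooth family of vacuum data through the given data, smooth up to the conformal boundary, develops for small parameters into a smooth family of conformal completions over $\mathcal Q$. This is Cauchy stability for Friedrich's conformal field equations [Fr86].

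On such a piece of $\mathcal I^+$ the Bondi mass is nonincreasing. If it is equal on two cuts, then the news, and hence the radiation field $\lim r\Psi_4$, vanishes between them [PR86]. We measure the Bondi mass in the rest frame of the Kerr end.

## 3 Proof of the gluing theorem

### 3.1 A strict subsolution from Minkowski space to Kerr

**Proposition 3.1.** *Let $0\le a\le M$. There is a strict subsolution whose sphere data at $v_1$ are $(\gamma_0,\gamma_0,0,-\gamma_0)$, those of the Minkowski unit sphere. Its state at $v_2$ is that of the Kerr horizon, up to scaling and a boost.*

*Proof.* We take $\gamma=A(v)\bar\gamma(v)$, where each $\bar\gamma(v)$ has the area form of $\gamma_0$. Then $\theta=A'/A$ depends only on $v$, and $A$ drops out of $\mathcal R$. With $\sigma=\frac12\bar\gamma'$,
$$\begin{aligned}
\mathcal R_{vv}&=-\theta'+\kappa\theta-\tfrac12\theta^2-|\sigma|^2,\\
\mathcal R_{vA}&=\varpi'+\theta\varpi-d\kappa+\operatorname{div}\sigma,\\
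\mathcal R_{AB}&=\underline\chi'+\kappa\underline\chi-E-\tfrac12\theta\hat{\underline\chi}+O(|\sigma||\underline\chi|),
\end{aligned}\tag{3.1}$$
where the hat denotes the trace-free part. We prescribe $(\bar\gamma,\theta,\kappa,\varpi,\underline\chi)$ and recover $A$ from $A(v_1)=1$. Two observations will be used.

*Joining.* Strict subsolutions on adjacent intervals can be joined if their states agree at the common endpoint. To do so, mollify $\theta,\kappa,\varpi,\underline\chi$ and the matrix logarithm of $\bar\gamma$ in $v$ near that point. The state changes little, and $(\theta',\kappa,\varpi',\underline\chi',\sigma)$ stays close to a convex combination of its two one-sided limits. The tensor $\mathcal R$ is affine in these variables apart from the concave term $-|\sigma|^2dv^2$, so it stays positive.

*Slow motion.* Call a tuple $(\bar\gamma,\theta,\kappa,\varpi,\underline\chi)$ on one sphere *admissible* if (3.1) is positive definite when $\theta',\varpi',\underline\chi',\sigma$ are set to zero. A compact path of admissible tuples, traversed slowly enough in either direction, is a strict subsolution.

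**Step 1: the Minkowski end.** Take $\bar\gamma=\gamma_0$, $\kappa=1$, $\varpi=0$ and $\underline\chi=-\beta(v)\gamma_0$. Then
$$\mathcal R=(-\theta'+\theta-\tfrac12\theta^2)\,dv^2+(1-\beta-\beta')\gamma_0.$$
The choice $\theta=2-v$, $\beta=1-v/2$ on $[0,1]$ is a strict subsolution starting at the Minkowski sphere. The tuples with $\beta=\frac12$ and $0<\theta\le1$ are admissible, so we can go on to make $\theta$ as small as we wish.

**Step 2: the middle.** Let $\mathcal G$ be the set of $(\bar\gamma,\kappa,\varpi,\underline\chi)$ for which $\kappa$ is a positive constant and $\kappa\underline\chi-E>0$. It is path connected, since $\bar\gamma$, $\kappa$, $\varpi$ and the positive tensor $\kappa\underline\chi-E$ can be chosen independently. Along a compact path in $\mathcal G$, the tuples are admissible for all small $\theta>0$, because $\mathcal R_{vv}\sim\kappa\theta$ and $\mathcal R_{vA}=O(\theta)$. Hence we can reach any element of $\mathcal G$, with any sufficiently small $\theta>0$.

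**Step 3: the Kerr end for $a<M$.** On $[-\delta,0]$, keep $\bar\gamma,\varpi,\underline\chi$ at their Kerr values and set $\kappa=\kappa_K/2$, $\theta=-v$. By Lemma 2.1,
$$\mathcal R=dv^2-\tfrac12\kappa_K\underline\chi_K+O(\delta)>0.$$
For small $\delta$, the state at $v=-\delta$ is reached by Step 2.

**Step 4: the Kerr end for $a=M$.** We choose small positive constants $\eta$, $\lambda$, $\delta$, in this order. Define, at $q=1$,
$$P=2\eta Y^{-2}\gamma_1+(4-2\eta)Z\otimes Z>0.$$
In the norm dual to $P$ we have $|Z|^2\le(4-2\eta)^{-1}$, and a one-form of size $O(\eta)$ has norm $O(\eta^{1/2})$.

On $[-1,0]$ take $\bar\gamma=\gamma_q$ and $\varpi=\varpi_{q,j}$, with
$$q=1+\eta\delta v,\quad j=1+\delta v,\quad \theta=-\frac{\delta v}{10},\quad \kappa=\frac\theta2\log Y,\quad \underline\chi=\delta(\lambda\underline\chi_K+5vP).$$
At $v=0$ this is the extremal Kerr state boosted by $\delta\lambda$. By (2.4), $E=\delta vP+O(\delta^2)$. The choice of $\kappa$ gives $\theta\varpi-d\kappa=\theta jZ$. Up to errors $O(\delta^2)$,
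$$\mathcal R_{vv}=\frac\delta{10},\qquad \mathcal R_{vA}=\delta\Big(\big(1-\tfrac v{10}\big)Z+O(\eta)\Big),\qquad \mathcal R_{AB}=\delta(5-v)P.$$
This is positive definite by the Schur complement test, since $\frac{(1.1)^2}{4\cdot5}<\frac1{10}$.

Now freeze $\bar\gamma,\varpi,\underline\chi$ at their values at $v=-1$. For any $0<\theta\le\delta/10$, put $\kappa=\frac1{10}+\frac\theta2\log Y$. With the derivative terms dropped, (3.1) becomes
$$\mathcal R_{vv}=\theta\big(\tfrac1{10}+O(\delta)\big),\qquad \mathcal R_{vA}=\theta\big(Z+O(\delta)\big),\qquad \mathcal R_{AB}=\delta\big(\tfrac12P+O(\lambda+\delta)\big).$$
These tuples are admissible, since $\frac{\theta^2}{4}\cdot\frac2\delta\le\frac\theta{20}<\frac\theta{10}$. Moving slowly towards the past, we can therefore make $\theta$ arbitrarily small. For very small $\theta$, the term $\frac\theta2\log Y$ can be removed from $\kappa$ through admissible tuples. The result lies in $\mathcal G$, and Step 2 applies. ∎

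### 3.2 Replacing Ricci curvature by gravitational waves

**Proposition 3.2.** *Let $x$ be a strict subsolution whose state at $v_2$ is that of a Kerr horizon. There are vacuum null data on $C$ which equal the Kerr horizon data near $v_2$, and whose sphere data at $v_1$ are arbitrarily close in $C^\infty(S^2)$ to those of $x$.*

The main step is the removal of a single square.

**Lemma 3.3.** *Let $x$ be any null data. Let $f$ be smooth and supported in a small coordinate ball in the interior of $C$, and let $\phi$ be a smooth function on that ball with $\phi'\neq0$. For small $\epsilon>0$ there are null data $x_\epsilon$ with*
$$\mathcal R[x_\epsilon]=\mathcal R[x]-f^2\,d\phi\otimes d\phi.\tag{3.2}$$
*They equal $x$ near $v_2$, and converge to $x$ in $C^\infty$ near $v_1$ as $\epsilon\to0$.*

*Proof.* **Step 1: two-scale expansions.** Let $\mathcal A$ be the class of families on $C$ with an expansion
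$$F_\epsilon(p)\sim\sum_{n\ge0}\epsilon^nF_n\big(p,\phi(p)/\epsilon\big).$$
Here $F_n(p,\tau)$ is smooth, $2\pi$-periodic in $\tau$, and independent of $\tau$ for $p\notin\operatorname{supp}f$. The expansion means that for each $m$, all long enough partial sums have error $O(\epsilon^m)$ in $C^m$. Write $\langle\cdot\rangle$ for the mean in $\tau$, and let $\mathcal A_0$ be the subclass with $\langle F_0\rangle=0$.

The class $\mathcal A$ is closed under products and smooth functions. The subclass $\mathcal A_0$ contains $\epsilon\mathcal A$ and the first derivatives of elements of $\epsilon\mathcal A$. It is preserved under multiplication by families whose leading term is independent of $\tau$.

Suppose that $X'=FX+G$ with $F,G\in\mathcal A$, and that $X(v_2)$ is smooth and independent of $\epsilon$. We claim that
$$X\in\mathcal A,\qquad \partial_\tau X_0=0,\qquad X_0'=\langle F_0\rangle X_0+\langle G_0\rangle.\tag{3.3}$$
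The coefficients must satisfy
$$\phi'\partial_\tau X_{n+1}=-\partial_vX_n+\sum_{i\le n}F_iX_{n-i}+G_n.$$
Vanishing of the mean of the right side is a linear ODE for $\langle X_n\rangle$. The equation then determines $X_{n+1}-\langle X_{n+1}\rangle$, which vanishes off $\operatorname{supp}f$. Grönwall's inequality bounds the remainders, with a loss of at most $\epsilon^{-1}$ per derivative. This proves (3.3).

**Step 2: the wave.** Let $g$ be the metric (2.1). Since $L\phi\ne0$, we can extend $\phi$ off $C$ so that $\xi=d\phi$ is null. The orthogonal complement of $\partial_v$ and $\xi^\sharp$ is a spacelike plane. Choose a symmetric trace-free tensor $e$ on this plane with $|e|^2=8$, extend $f$ independently of $y$, and set
$$\tilde g=g+\epsilon f\sin(\phi/\epsilon)\,e.$$
Since $\tilde g(\partial_v,\cdot)=g(\partial_v,\cdot)$, the hypersurface $C$ is still null, with the same $L$ and $\kappa$. Its data $\tilde x$ lie in $\mathcal A$, and $\tilde\gamma-\gamma\in\epsilon\mathcal A$.

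The Christoffel symbols of $\tilde g$ have leading term $\Gamma+B$, where
$$B^\lambda_{\mu\nu}=\tfrac12f\cos\tau\,(\xi_\mu e^\lambda_\nu+\xi_\nu e^\lambda_\mu-\xi^\lambda e_{\mu\nu}).$$
We have $\xi_\lambda B^\lambda_{\mu\nu}=0$ and $B^\lambda_{\lambda\nu}=0$, so $\mathrm{Ric}(\tilde g)$ has no term of order $\epsilon^{-1}$. At order one, the terms linear in $B$ and the $\tau$-derivatives have mean zero. The mean is therefore
$$\mathrm{Ric}(g)_{\mu\nu}-\langle B^\lambda_{\mu\sigma}B^\sigma_{\nu\lambda}\rangle=\mathrm{Ric}(g)_{\mu\nu}-f^2\xi_\mu\xi_\nu.$$
Thus the error $D=\mathcal R[\tilde x]-\mathcal R[x]+f^2d\phi\otimes d\phi$ lies in $\mathcal A_0$.

**Step 3: the correction.** Put $x_\epsilon=(\Omega^2\tilde\gamma,\kappa,\tilde\varpi+\alpha,\tilde{\underline\chi}+\beta)$. We solve (3.2) backwards from the values $(\Omega,\Omega',\alpha,\beta)=(1,0,0,0)$ at $v_2$.

The $vv$ component is the linear equation
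$$\Omega''+(\tilde\theta-\kappa)\Omega'=\tfrac12D_{vv}\Omega.$$
By (3.3), both $\Omega-1$ and $\Omega'$ lie in $\epsilon\mathcal A$. The second fact forces $\partial_\tau\Omega_1=0$. Hence all first derivatives of $\Omega$ lie in $\epsilon\mathcal A$, and all second derivatives lie in $\mathcal A_0$.

Modulo $\epsilon\mathcal A$, the $vA$ component reads
$$\alpha_A'+\tilde\theta\alpha_A=-D_{vA}+\partial_A(\Omega'/\Omega).$$
The right side is in $\mathcal A_0$, so $\alpha\in\epsilon\mathcal A$ by (3.3).

Modulo $\epsilon\mathcal A$, and for some linear map $F\in\mathcal A$, the $AB$ component reads
$$(\beta'+F\beta)_{AB}=-D_{AB}+\partial_A\alpha_B+\partial_B\alpha_A+(\Delta_{\tilde\gamma}\log\Omega)\tilde\gamma_{AB}.$$
The right side is again in $\mathcal A_0$, so $\beta\in\epsilon\mathcal A$.

Near $v_1$ we have $\tilde x=x$, and there the elements of $\epsilon\mathcal A$ tend to zero in $C^\infty$. ∎

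*Proof of Proposition 3.2.* Near any point of $C$ we can write $\mathcal R[x]$ as a combination of six squares $d\phi_i\otimes d\phi_i$ with smooth positive coefficients. Here the $\phi_i$ are linear in local coordinates, and the squares form a basis of the symmetric tensors. A small perturbation of the $\phi_i$ ensures $\phi_i'\ne0$. A partition of unity by squares then gives a finite sum
$$\mathcal R[x]=\sum_if_i^2\,d\phi_i\otimes d\phi_i.$$

Let $0\le\zeta(v)\le1$ vanish near both ends and equal one on $[v_1+\delta,v_2-\delta]$. On $[v_2-\delta,v_2]$, reparametrize the path of conformal classes, with bounded speed, so that it is constant near $v_2$. On the same interval, interpolate $\kappa$ to its Kerr value.

Solve (2.2) backwards from $v_2$ with Ricci tensor $\zeta^2\mathcal R[x]$. Near $v_2$ the solution is the Kerr horizon. As $\delta\to0$, the coefficients of the ODEs converge to the original ones in $L^1_vC^m(S^2)$ for every $m$. So the solution exists on $C$ for small $\delta$, and its sphere data at $v_1$ converge to those of $x$.

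Fix $\delta$ and apply Lemma 3.3 to the pairs $(\zeta f_i,\phi_i)$ in turn, choosing each $\epsilon$ after the previous ones. ∎

### 3.3 Filling in the bottom sphere

Let $B\subset\mathbb R^3$ be the open unit ball. For Cauchy data $U=(g,k)$, let $\Phi(U)$ denote the vacuum constraint map. *Killing initial data* are solutions of the adjoint equation $D\Phi_U^*X=0$. Distributional solutions are smooth, since this system is overdetermined elliptic. For vacuum data they generate Killing fields of the development [Mo75].

**Lemma 3.4.** *There are smooth vacuum data $U_*$ on $\{|y|<5/4\}$, arbitrarily close to flat data in $C^\infty$, with no nonzero Killing initial data on $B$.*

*Proof.* Let $n_1,\dots,n_4$ be the unit vectors to the vertices of a regular tetrahedron, and put $\ell_i=y\cdot n_i-t$. Let $H$ be smooth, zero on $(-\infty,0.9]$ and positive elsewhere. Add to the Minkowski metric the four plane waves
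$$\epsilon H(\ell_i)\,(p_i^2-q_i^2)\,d\ell_i^2,$$
where $p_i,q_i$ are Cartesian coordinates orthogonal to $n_i$. Their supports are disjoint near $\{t=0,\ |y|\le5/4\}$, so the metric is vacuum there. Let $U_*$ be the data at $t=0$.

In the flat central region, a Killing field is the sum of a Lorentz generator and a translation. It preserves the set where the curvature is nonzero, so it is tangent to the four hyperplanes $\{\ell_i=0.9\}$. Its Lorentz part thus has four distinct null eigendirections and vanishes. The translation is annihilated by the four independent covectors $d\ell_i$ and vanishes too. A Killing field that is zero on an open set is zero everywhere. ∎

We cut $U_*$ off to flat data outside a neighborhood of $\bar B$. Let $\varrho$ be the signed distance to $\partial B$ in its metric.

**Proposition 3.5.** *If $U_*$ is close enough to flat data, there is $\eta>0$ with the following property. Let $(g,k)$ be smooth vacuum data on a collar $\{0\le\varrho<\varrho_0\}$ of any width. Assume that $(g,\partial_\varrho g,k)$ along $\partial B$ is $\eta$-close in $C^3(\partial B)$ to the corresponding triple for $U_*$. Then, after the collar is narrowed, $(g,k)$ extends to smooth vacuum data on a ball $B'\supset\bar B$. In their development, the past domain of dependence of each compact subset of $B'$ is compact. The extension is stable under small perturbations of $(g,k)$.*

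*Proof.* **Step 1: an approximate extension.** Extend $(g,k)$ smoothly across $\partial B$ by a fixed linear extension operator. Split $(g,k)-U_*$ into a Taylor polynomial in $\varrho$, of degree one for $g$ and degree zero for $k$, and a remainder. Multiply the polynomial by a fixed cutoff, and the remainder by a cutoff to $|\varrho|\lesssim\delta$. Adding both to $U_*$ gives a smooth pair $U$ which equals $(g,k)$ on a narrow collar.

A smooth function which is $O(\varrho^m)$, cut off at scale $\delta$, has $H^s$ norm $O(\delta^{m+1/2-s})$, by interpolation between integer values of $s$. Hence
$$\|U-U_*\|_{H^{9/4}\times H^{5/4}}\le C\eta+C(g,k)\,\delta^{1/4}.$$
Choose $\delta$ so that the second term is at most $\eta$. The error $e=1_B\Phi(U)$ is smooth, because $\Phi(U)$ vanishes on the outer collar. It is $O(\eta)$ in $H^{1/4}$, because $1_B$ is a bounded multiplier on that space.

**Step 2: the flat operator.** After an algebraic change of variables, the linearization of $\Phi$ at flat data is $D\Phi_0(h,\pi)=(\partial_i\partial_jh^{ij},\partial_j\pi^{ij})$. On $B$ its cokernel consists of ten moments, taken against affine functions and Euclidean Killing fields. Cut these test functions off outside $\bar B$. Let $\Pi$ be a projection onto a ten-dimensional subspace of $C_c^\infty(B)$ whose kernel is given by the vanishing of the moments.

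There is a pseudodifferential operator $\mathsf S$, of orders $-2$ and $-1$ on the two components, which preserves support in $\bar B$ and satisfies
$$D\Phi_0\mathsf Sf=(1-\Pi)f\qquad\text{if }\operatorname{supp}f\subset\bar B$$
(compare [MOT23]). Indeed, Bogovskii's operator $\mathsf B$ has order $-1$, preserves support in $\bar B$, and inverts the divergence on functions of mean zero [CM10]. We cut it off outside $\bar B$ and apply it after $1-\Pi$. For the scalar component, take $h^{ij}=\mathsf B^{(i}\mathsf B^{j)}f$. For the vector component, take
$$T^{ij}=\mathsf B^jf^i,\qquad W^{ijk}=\mathsf B^kT^{[ij]},\qquad \pi^{ij}=T^{(ij)}+\partial_k(W^{ikj}+W^{jki}).$$
The moment conditions ensure that each argument of $\mathsf B$ has mean zero.

**Step 3: the nonlinear equation.** We seek $w=\mathsf Sf+w_0$, with $w_0\in C_c^\infty(B)$, such that
$$\mathcal F:=\Phi(U+w)-\Phi(U)+e=0.$$
For $f$ supported in $\bar B$, this follows from the pair of equations
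$$f+(1-\Pi)(\mathcal F-D\Phi_0\mathsf Sf)=0,\qquad \Pi\mathcal F=0.\tag{3.4}$$
Near flat data, $\Phi$ is a smooth map from $H^{9/4}\times H^{5/4}$ to $H^{1/4}$. At $(U,e,f,w_0)=(U_*,0,0,0)$, the derivative of the first equation in $f$ is close to the identity. So it has a unique small solution $f(U,e,w_0)\in H^{1/4}(\mathbb R^3)$. The same argument in the closed subspace of functions supported in $\bar B$ shows that $\operatorname{supp}f\subset\bar B$.

Substitute $f$ into the second equation, and let $\Lambda$ be its derivative in $e$ at the base point. Then $\Lambda$ is the identity on the range of $\Pi$, and the derivative in $w_0$ is $\Lambda D\Phi_{U_*}$. This derivative maps $C_c^\infty(B)$ onto the range of $\Pi$. Otherwise a nonzero linear form $\ell$ would annihilate its image, and $\ell\circ\Lambda$ would be nonzero Killing initial data on $B$.

Restrict $w_0$ to a ten-dimensional subspace on which the derivative is invertible. The implicit function theorem now solves (3.4) for small $\eta$.

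**Step 4: regularity.** The translate $f(\cdot+b)$ solves the first equation in (3.4) with $U,e,w_0$ translated and $\Pi,\mathsf S$ conjugated by the translation. All of these depend smoothly on $b\in\mathbb R^3$ in the norms used above. So $b\mapsto f(\cdot+b)$ is smooth into $H^{1/4}$, and $f$ is smooth. Including the data among the parameters in this argument gives stability.

The pair $U+w$ is vacuum on a ball $B'\supset\bar B$ and equals $(g,k)$ on $B'\setminus B$. It is close to flat data in $H^{9/4}\times H^{5/4}$, so (E2) applies. The resulting metric is vacuum in $D(B')$ and has nearly Minkowskian light cones. The past domain of dependence of a compact subset of $B'$ is therefore compact and contained in $D(B')\cap\{t>-2\}$. ∎

### 3.4 Gluing to any exterior close to Kerr

**Theorem A.** *Let $M>0$, $|a|\le M$ and $0<\delta_0<r_+$. Let $d_0$ be the Kerr data on $N_{r_+-\delta_0}$. There exist $r_0\in(r_+-\delta_0,r_+)$, $c_0>0$, a $C^\infty_{\rm loc}$ neighborhood $\mathcal V$ of $d_0$ among smooth vacuum data, and a stable map $d\mapsto\Psi(d)$ from $\mathcal V$ to smooth vacuum data on $\Sigma\cong\mathbb R^3$, with these properties:*

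1. *The future development of $\Psi(d)$ contains $N_{r_0}$ as an acausal spacelike hypersurface with induced data $d$.*
2. *Outside a fixed compact set, $\Sigma$ coincides with the end of $N_{r_0}$.*
3. *$\Sigma\subset J^-(N_{r_++c_0})$.*

*Proof.* It suffices to prove the statement with $r_0=r_+$. We can then apply it to the pullback of $d$ by a compactly supported radial diffeomorphism, close to the identity, which moves $\{r=r_+\}$ slightly inwards. This gives $r_0<r_+$ at the cost of halving $c_0$. By scaling, we may take $M$ to be the mass produced by Proposition 3.1.

**Step 1: the null hypersurface.** Take the subsolution of Proposition 3.1. Positivity of $\mathcal R$ is an open condition. So, for $U_*$ close enough to flat data, we can perturb the subsolution near $v_1$ to have the sphere data of $\partial B$ in $U_*$. Here $L=n+\nu$ and $\underline L=n-\nu$, with $n$ and $\nu$ the future and outward unit normals.

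Fix this $U_*$, and hence the constant $\eta$ of Proposition 3.5. Proposition 3.2 gives vacuum data on $C$ which are Kerr near $v_2$, with an error at $v_1$ much smaller than $\eta$. We identify the top sphere with $S=N\cap\{r=r_+\}$.

For $d$ near $d_0$, consider the outgoing null hypersurface through $S$ in the local development of $d$. Its data near $v_2$ are close to those of Kerr. Interpolate their conformal class and $\kappa$ with those just constructed, and solve $\mathcal R=0$ backwards. This gives vacuum data on $C$ which depend stably on $d$.

**Step 2: a Cauchy surface.** Solve the characteristic problem to the past of $C$ and of the ingoing null hypersurface through $S$. By (E1) we obtain a double null slab $\{-\delta\le u\le0,\ v_1\le v\le v_2\}$, with $C=\{u=0\}$ and $\delta$ uniform in $d$. Near $S$ it agrees with the development of $d$, so for small $\delta$ the two fit together smoothly.

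For $d=d_0$, choose a spacelike hypersurface in the slab which runs outwards from the bottom sphere. Along that sphere, let its unit normal be $\frac12(L+\underline L)$, and bend it so that $k(\nu,\nu)$ equals the value for $U_*$. In Gaussian coordinates, the remaining components of $(g,\partial_\varrho g,k)$ are
$$\gamma,\qquad \chi-\underline\chi,\qquad \tfrac12(\chi+\underline\chi),\qquad \varpi.$$
Proposition 3.5 therefore fills in a ball $B'$. By stability it does so for all nearby $d$, with the same coordinate hypersurface.

Continue outwards along $\{u+\delta'(u+v-v_1+1)=0\}$, with $\delta'\ll\delta$, and then along $N$. Each piece is spacelike. Rounding the two corners, and narrowing $B'$ if necessary, we obtain smooth vacuum data on a manifold $\Sigma_+\cong\mathbb R^3$. Let $\mathcal M$ be their maximal development in both time directions.

Consider the compact region between $\Sigma_+\setminus B$ and $C\cup N$. A past-directed causal curve starting there with $u<0$ cannot reach $C$ or exit through $N$, so it meets $\Sigma_+$. Hence $N_{r_+}$ embeds in $\mathcal M$ as an acausal hypersurface.

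Choose a closed ball $B''\subset B'$ with $\bar B$ in its interior. On the part of $\Sigma_+\setminus B''$ near $C$, the function $u$ is bounded away from zero. Following outgoing null geodesics to $N$ gives
$$\Sigma_+\setminus B''\subset J^-(N_{r_++c_0})\tag{3.5}$$
for some $c_0>0$ independent of $d$.

**Step 3: moving the Cauchy surface to the past.** Let $d=d_0$. By Proposition 3.5, $\mathcal K=D^-(B'')$ is compact. Choose a finite set whose chronological future $F$ contains $\mathcal K$.

By [BS06] there are Cauchy temporal functions $\mathfrak t$ on $\mathcal M$ and $\mathfrak t_F$ on $F$, with $\Sigma_+=\{\mathfrak t=0\}$. Let $h\ge0$ be smooth and nondecreasing, zero near $-\infty$, and so large that $\mathfrak t+h(\mathfrak t_F)>0$ on $\mathcal K$. Since $\mathfrak t_F\to-\infty$ at $\partial F$, the function $h(\mathfrak t_F)$ extends smoothly by zero. Then
$$\Sigma=\{\mathfrak t+h(\mathfrak t_F)=0\}$$
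is a smooth spacelike Cauchy surface in $J^-(\Sigma_+)\setminus\mathcal K$. It differs from $\Sigma_+$ only in the relatively compact set $F\cap J^-(\Sigma_+)$.

Every point of $\Sigma$ either lies in the open subset $\Sigma_+\setminus B''$ of $\Sigma_+$, or is joined to it by a future timelike curve. By compactness and Cauchy stability, the same $\Sigma$ has this property for all $d$ near $d_0$. Let $\Psi(d)$ be the data it carries. Property 3 follows from (3.5). ∎

## 4 Gravitational collapse across extremality

We scale to $M=1$ and consider $a$ close to $1$.

### 4.1 The passage through $r=M$

Given $0<r_0<1$, define
$$G_a(r)=\int_{r_0}^r\Big(\frac{2(r^2+a^2)}\Delta-1-\frac{a^2}{r^2+a^2}\Big)dr,\qquad w=t-G_a(r).$$
These are defined for all $r>0$ if $a>1$, and for $r<1$ if $a=1$. The function $G_a$ is increasing, and $G_1(r)\to\infty$ as $r\uparrow1$. By (2.3),
$$\rho^2|dw|^2=a^2\sin^2\vartheta-2a^2+\frac{a^4\Delta}{(r^2+a^2)^2}<0.$$
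So $t$ and $w$ both decrease along past-directed causal curves. For $a>1$ and $R\ge r_0$, it follows that
$$\{t\ge0,\ w<-G_a(R)\}\subset D^+(N_R).\tag{4.1}$$
Along an outgoing principal null geodesic, $dv/dr=2(r^2+a^2)/\Delta$. The total increase of $w$ is therefore at most
$$\int_0^\infty\frac{a^2\,dr}{r^2+a^2}<2.\tag{4.2}$$

Up to a constant, $w-a\arctan(r/a)$ is the outgoing Kerr time. In the *outgoing chart*
$$\Big(w,\ r^{-1},\ \vartheta,\ \varphi-2\int_{r_0}^r\frac a\Delta\,dr\Big),$$
the metric $r^{-2}g$ extends to $0<r\le\infty$ and is jointly smooth in $a$, including at $a=1$. For $a=1$, this chart continues the region $r<1$ through its Cauchy horizon to a second null infinity. For $a>1$, its boundary $r=\infty$ is the original $\mathcal I^+$.

For $r_0<r_2<1$, let $\mathcal S$ be the spacelike hypersurface in this chart which follows $N$ for $r_0<r\le r_2$ and then follows $\{w=-G_a(r_2)\}$ to $r=\infty$, with the corner rounded. The set
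$$\mathcal Q=J^+(\mathcal S)\cap\{w\le-1\}$$
is compact in the conformal completion and lies in $D^+(\mathcal S)$.

### 4.2 A pulse behind the extremal horizon

**Proposition 4.1.** *There is $\delta_0>0$ such that the following holds for each $r_0\in(1-\delta_0,1)$. There exist radii $r_0<r_1<r_2<1$ and a smooth family $d_{a,\mu}$ of smooth vacuum data on $N_{1-\delta_0}$, for $(a,\mu)$ near $(1,0)$, such that:*

1. *$d_{a,\mu}$ equals the Kerr data with parameters $(1,a)$ on $N_{r_1}$, and everywhere if $\mu=0$.*
2. *The corresponding data on $\mathcal S$ develop over $\mathcal Q$. The Bondi mass $m(a,\mu)$ of the last cut is continuous, and $m(1,\mu)<1$ for all small $\mu\ne0$.*

*Proof.* **Step 1: the data.** Let $\underline C$ be a short piece of the ingoing null hypersurface through $\{t=-\delta_1,\ r=1\}$. Give it an axisymmetric affine parameter $s\in[-s_0,s_0]$ which vanishes on that sphere. Add a short outgoing null hypersurface starting at $\{s=-s_0\}$. For $\delta_0\ll\delta_1\ll s_0$, the future development of this pair contains $N\cap\{|r-1|\le\delta_0\}$ in its interior. This fixes $\delta_0$.

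Let $S'=\{s=s_1\}\subset\underline C$, with $s_1>0$ small, and take $a=1$. By axisymmetry, the outgoing null normal at the north pole of $S'$ generates a principal null geodesic $\Gamma$. It meets $N$ at a radius which tends to $1$ as $s_1\to0$. By (4.2), we can fix $s_1$ so that this radius exceeds $r_0$ and $\Gamma$ reaches $r=\infty$ in the outgoing chart with $w<-2$.

Since $S'$ is strictly inside the horizon, $J^+(S')\cap N\subset\{r<r_1\}$ for some $r_1<1$. The same inclusion holds for $a$ near $1$. Choose any $r_2\in(r_1,1)$.

Let $e$ be a symmetric trace-free endomorphism field on the sections of $\underline C$, nonzero along the north polar generator. Let $f(s)$ be smooth and zero for $s\le s_1$. Replace the conformal class $[\gamma]$ on $\underline C$ by $[\gamma\exp(\mu fe)]$, solve the constraint ODEs, and apply (E1). The solution is Kerr outside $J^+(S')$. Its data on $N$, continued outwards by Kerr, define $d_{a,\mu}$.

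By (E3), the data on $\mathcal S$ develop over $\mathcal Q$, smoothly in $(a,\mu)$. The first cut has Bondi mass $1$. It remains to choose $f$ so that, at $a=1$, the radiation field has nonzero $\mu$-derivative at $\mu=0$ somewhere in $\{w<-1\}$.

**Step 2: the pulse radiates.** Put $\psi_f=r\,\partial_\mu\Psi_4|_{\mu=0}$, in the Kinnersley tetrad. This quantity is invariant under first-order changes of gauge and tetrad, and it satisfies the rescaled Teukolsky equation [Te73]. In the outgoing chart, that equation has the form
$$\Box_{r^{-2}g}\psi+(\text{terms of order at most one})=0,\tag{4.3}$$
with coefficients smooth across $r=\infty$ (see [MZ21, Section 3]; the computation is algebraic and holds for all $a$). The boundary value of $\psi_f$ is the linearized radiation field.

Suppose that this boundary value vanishes on $\{w<-1\}$ for every smooth $f$ as above. The trace of $\psi_f$ on $\underline C$ is obtained from $f$ by linear ODEs and finitely many differentiations, and it determines $\psi_f$. By approximation and energy estimates for (4.3), the boundary value also vanishes for $f=(s-s_1)_+^n$ with $n$ large. For this $f$, the solution $\psi_f$ is $C^2$.

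Null infinity is characteristic for (4.3). Hence the extension of $\psi_f$ by zero across it is a weak solution near the endpoint of $\Gamma$. The wave front set of a solution is invariant under the null bicharacteristic flow [Hö85, Theorem 26.1.1]. So it contains no covector dual to the tangent of $\Gamma$.

Now let $C'$ be the outgoing null hypersurface from $S'$. Near $S'$, the function $\psi_f$ vanishes to the past of $C'$ and is smooth up to $C'$ from the future. Its wave front set there is conormal to $C'$. By the previous paragraph, $\psi_f$ is thus smooth near a point of $\Gamma$, and so all its transverse derivatives vanish on $C'$ near that point.

These derivatives satisfy a triangular homogeneous system of transport equations along the generators of $C'$. They therefore vanish at the pole of $S'$ as well. But the polar generator of $\underline C$ is an ingoing principal null geodesic. Along it, $\psi_f$ is a nonzero multiple of the linearized curvature component
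$$\underline\alpha=-\tfrac12\big(\partial_s^2f+\operatorname{tr}\underline\chi\,\partial_sf\big)e+O\big((s-s_1)^{n-1}\big).$$
This vanishes only to order $n-2$ at $s=s_1$, which is a contradiction.

Hence some smooth $f$ has a nonzero linearized radiation field. For this $f$ and small $\mu\ne0$, (E3) gives $m(1,\mu)<1$. ∎

### 4.3 Proofs of Theorem 1 and the corollaries

*Proof of Theorem 1.* Take $\delta_0$ from Proposition 4.1. Take $r_0,c_0,\mathcal V$ from Theorem A for extremal Kerr, and then the family $d_{a,\mu}$. Fix $\mu\ne0$ so small that $d_{1,\mu}\in\mathcal V$ and $2c:=1-m(1,\mu)>0$.

Choose $\varepsilon$ so that, for $|a-1|<\varepsilon$, we have $d_{a,\mu}\in\mathcal V$ and $m(a,\mu)\le1-c$. Require also that $r_+<1+c_0$ when $a\le1$. Set $\Psi_a=\Psi(d_{a,\mu})$. The region $D^+(N_{r_1})\subset\mathcal M_a$ is exactly Kerr.

**(i)** Let $a\le1$. Since $r_1<1\le r_+$, the exact Kerr region contains $\mathcal E_a=\{t\ge0,\ r>r_+\}$, its horizon, and a complete $\mathcal I^+$. Thus $J^-(\mathcal I^+)=I^-(\mathcal E_a)$.

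A past-directed causal curve can leave $\mathcal E_a$ only through the acausal hypersurface $N_{r_0}$. Hence $\{t\ge0,\ r=r_+\}$ belongs to the event horizon. Since $\Sigma$ and $N$ agree for large $r$, the closure of $J^-(\mathcal I^+)$ is $J^-(\overline{\mathcal E_a})$, which is the union of $\overline{\mathcal E_a}$ and a compact set. Finally,
$$\Sigma\subset J^-(N_{1+c_0})\subset J^-(\mathcal I^+).$$
The last inclusion also holds for $a>1$, after decreasing $\varepsilon$. This follows from (4.1) and (4.2), because $G_a(1)\to\infty$ as $a\downarrow1$.

**(ii)** In the exact Kerr region of $\mathcal M_1$, let
$$\mathcal O=\{t>0,\ r\ge1\}\cup\{t>0,\ r<1,\ w<-G_1(r_1)-3\}.$$
This set is open because $G_1\to\infty$ at $r=1$. So $\mathcal U=I^-(\mathcal O)$ is an open set containing $J^-(\overline{\mathcal E_1})$.

The functions $G_a$ are increasing and converge to $G_1$ locally uniformly in $r<1$. Hence any compact subset of $\mathcal O$ lies in $\{w<-G_a(r_1)-3\}$ for $a>1$ close to $1$. By (4.1) and (4.2), the outgoing principal null geodesics from it stay in the exact Kerr region
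$$\mathcal W_a=\{t\ge0,\ w\le-G_a(r_1)-1\}$$
and reach $\mathcal I^+$. A compact subset of $\mathcal U$ lies in the chronological past of finitely many points of $\mathcal O$. This persists for nearby $a$ by Cauchy stability, which proves the visibility statement.

Suppose that $\mathcal U$ contains a closed trapped surface $T$. For $a>1$ close to $1$, it is still trapped, and its future contains one of the geodesics just described. Its future misses the far part of $N$. So there are points of $\partial J^+(T)\cap\mathcal W_a$ with $r\to\infty$.

The generators from $T$ to these points subconverge to a future inextendible generator of $\partial J^+(T)$. This generator lies in $J^-(\mathcal W_a)$, the union of $\mathcal W_a$ and a compact set. It therefore escapes to $r=\infty$ in Kerr and is complete. This contradicts Raychaudhuri's equation.

**(iii)** For $a>1$, the hypersurface $\mathcal S$ lies in $D^+(N_{r_0})$. So $\mathcal M_a$ contains its development over $\mathcal Q$, whose conformal boundary continues the Kerr part of $\mathcal I^+$. The Bondi mass equals $1$ up to the first cut of $\mathcal Q$, and equals $m(a,\mu)\le1-c$ on the last. The Bondi time between these cuts is bounded as $a\downarrow1$, since the family over $\mathcal Q$ is smooth in $a$.

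In the Kerr part, normalize retarded time by
$$u=v-2\int_{3M}^r\frac{r^2+a^2}{\Delta}\,dr.\tag{4.4}$$
We have $\Delta=(r-1)^2+a^2-1$ and $r^2+a^2=\Delta+2(r-1)+2$. Therefore
$$u-w=2\int_{r_0}^{3}\frac{r^2+a^2}\Delta\,dr+O(1)=\frac{4\pi}{\sqrt{a^2-1}}+O(1).$$
Since $w=O(1)$ on the first cut, restoring $M$ completes the proof. ∎

*Proof of Corollary 1.* The point $\Gamma_1(T_1)$ lies on the event horizon. So $\Gamma_1(T)\in\mathcal U$ for some $T>T_1$, and part (ii) gives $\liminf_{a\downarrow1}T_a\ge T$.

If $T<T_1$, then $\Gamma_1(T)$ lies in the chronological past of a point with $t>0$ and $r>1$. Since $r_+\to1$, Cauchy stability gives $\liminf_{a\uparrow1}T_a\ge T_1$.

Finally, suppose that $\Gamma_a(T)$ is visible along a sequence $a\uparrow1$, for some $T$ slightly larger than $T_1$. Each such point lies in $\overline{\mathcal E_a}$, or in the causal past of $N\cap\{r_+\le r\le R\}$ for a fixed $R$. The limit curve lemma gives $\Gamma_1(T)\in J^-(\overline{\mathcal E_1})$. All earlier points of $\Gamma_1$ are then visible, which contradicts $T>T_1$. ∎

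*Proof of Corollary 2.* Apply Theorem A with $d=d_0$ and repeat the proof of (i). ∎

## Appendix A. Proof of Lemma 2.1

Let $\gamma=Q^{-1}dz^2+Q\,d\varphi^2$ and $\varpi=d\log p+J\,d\varphi$, where $Q,p,J$ are functions of $z$. Then $K=-Q_{zz}/2$. In the orthonormal frame $(Q^{1/2}\partial_z,\,Q^{-1/2}\partial_\varphi)$,
$$E_{11}=\frac{2Qp_{zz}+Q_zp_z}p+\frac{Q_{zz}}2,\qquad E_{22}-E_{11}=\frac{2J^2}Q-\frac{2Qp_{zz}}p,\qquad E_{12}=\frac Q{p^2}\Big(\frac{Jp^2}Q\Big)_z.$$
In our case $p^2=Y$ and $J=-jQ/Y$, so $E_{12}=0$. Moreover,
$$\frac{p_z}p=\frac{qz}Y,\qquad \frac{p_{zz}}p=\frac q{Y^2},\qquad Q_z=-\frac{2(1+q)^2z}{Y^2},\qquad Q_{zz}=-\frac{2(1+q)^2(1-3qz^2)}{Y^3}.$$
This gives $E_{11}=-(1-q^2)Y^{-2}$ and $E_{22}-E_{11}=2(j^2-q)QY^{-2}$, which is (2.4).

For Kerr, scale so that $r_+=1$. Then $q=a^2$ and $2M=1+q$. The Killing generator is $L=\partial_v+a(1+q)^{-1}\partial_\varphi$, and
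$$\gamma_K=(1+q)\gamma_q,\qquad \chi=0,\qquad \kappa_K=\frac{1-q}{2(1+q)}.$$
The data are invariant under $L$, so (2.2) gives $E=\kappa_K\underline\chi_K$.

The one-form $\underline L^\flat+2\,dv$ is a multiple of $dr$, and $\chi=0$. Hence $\underline\chi_K=-2H$, where $H$ is the restriction of $\nabla^2v=\frac12\mathcal L_{\nabla v}g$ to the sphere. Reading off $\nabla v$ from (2.3), we find
$$H_{\vartheta\vartheta}=\frac{1+q}Y,\qquad H_{\vartheta\varphi}=-\frac{(1+q)a^3z\sin^3\vartheta}{Y^2},\qquad H_{\varphi\varphi}=\frac{(1+q)\sin^2\vartheta}{2Y^3}\,b,$$
where
$$b=\big(4(1+q)-q(1-q)\sin^2\vartheta\big)Y-2(1+q)^2\ \ge\ (1-q)(2+q)+4qz^2.$$
The determinant of $H$ relative to $\gamma_K$ is $Y^{-4}(\frac b2-q^3z^2\sin^4\vartheta)$. It is positive for $q<1$, so $\underline\chi_K<0$.

Finally, let $a=M=1$. Since $L$ is Killing and $\nabla_AL=\varpi_AL$,
$$\varpi_AL_r=\tfrac12(\partial_AL_r-\partial_rL_A).$$
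On the horizon, $L_r=Y/2$, $\partial_rL_\vartheta=0$ and $\partial_rL_\varphi=Q$. Therefore $\varpi_K=\frac12d\log Y-QY^{-1}d\varphi=\varpi_{1,1}$. ∎
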